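\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{How many abelian schemes does a curve carry?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

The geometric Shafarevich problem for abelian varieties has a quantitative form: \emph{Fix a smooth connected quasi-projective complex variety $S$. Let $N(S,g)$ be the number of conjugacy classes of homomorphisms $\pi_1(S)\to \Sp_{2g}(\ZZ)$ which occur as the monodromy of a principally polarized abelian scheme over $S$. How fast does $N(S,g)$ grow with $g$?} Abelian schemes can move in continuous families, and passing to the monodromy discards these moduli.

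Faltings \cite{Faltings} proved that $N(S,g)$ is finite, extending the theorems of Parshin \cite{Parshin} and Arakelov \cite{Arakelov} on families of curves. Deligne \cite{Deligne} generalized this to polarized integral variations of Hodge structure; see \cite{ET} for recent work on uniformity in $S$. For families of curves, Caporaso \cite{Caporaso} made the finiteness uniform and Heier \cite{Heier} made it effective. Heier and Takayama \cite{HT} gave effective bounds for canonically polarized fibres. For abelian schemes, we know of no estimate in the literature for the growth in $g$.

We determine the order of magnitude of $\log N(B,g)$ for every hyperbolic curve $B$.

\begin{thm}\label{main}
Let $B$ be a hyperbolic curve whose fundamental group is generated by $r$ elements. Then
$$\tfrac12\, g^2\log g-O(g^2)\ \le\ \log N(B,g)\ \le\ (20r+10)\,g^2\log g+O_B(g^2).$$
For every smooth connected quasi-projective $S$ and $g\ge 2$, we have $\log N(S,g)\ll_S g^2\log g$.
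\end{thm}

The lower bound comes from the abundance of principal polarizations on a power of an elliptic curve, which Lipnowski and Tsimerman \cite{LT} used to count points of $A_g$ over finite fields. The main content of the theorem is the upper bound. It rests on the fact that a family over a fixed curve cannot be forced to lie deep in the cusp of $A_g$. We measure the periods of a principally polarized abelian variety with its Riemann form.

\begin{thm}\label{periods}
Let $B$ be a hyperbolic curve and $b\in B$. There is a constant $c=c(B,b)>0$ with the following property. For every principally polarized abelian scheme $A/B$ of relative dimension $g$, there is another one, $A'/B$, with the same monodromy, such that every nonzero period of $A'_b$ has length at least $c/g$. If $A$ has no nonzero isotrivial abelian subscheme, one can take $A'=A$.
\end{thm}

This is a geometric counterpart of Masser's matrix lemma \cite{Masser,Autissier}, which bounds periods from below in terms of the height over a number field. Theorem \ref{periods} is false with $c/g^{\alpha}$ in place of $c/g$ for any $\alpha<1/2$ (Example \ref{hecke}).

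The upper bound also holds with no restriction on the degree of a polarization. This makes the weight one case of Deligne's theorem quantitative.

\begin{thm}\label{unpolarized}
Let $U(S,g)$ be the number of isomorphism classes of local systems $H_1(A/S,\ZZ)$, where $A$ runs over all abelian schemes of relative dimension $g\ge2$ over $S$. Then $\log U(S,g)\ll_S g^2\log g$.
\end{thm}

Section 1 describes the obstacle to a direct count. Section 2 contains the main estimate: the Harder--Narasimhan slopes of the period lattice are functions on $B$, and their Dirichlet energy above height $t$ decays like $e^{-t}$. Section 3 deduces Theorem \ref{periods}. Section 4 proves the upper bound of Theorem \ref{main}, and then Theorem \ref{unpolarized}. Section 5 gives the lower bounds, and Section 6 lists what we leave open.

\section{Short periods and counting}

This section is motivation only. Deligne's proof starts from the Schwarz lemma, which shows that a fixed set of generators of $\pi_1(B)$ acts with bounded operator norm for the Hodge metric. The trace of each word is then a bounded integer. Finitely many traces determine the rational representation, and the Jordan--Zassenhaus theorem leaves finitely many lattices in it. The words needed get longer as $g$ grows, so this argument is expensive.

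It would be cheaper to record the matrices of the generators in a short basis of the lattice. But an operator of small norm can have enormous entries if the lattice is badly skewed.

\begin{exam}
Give $\ZZ^n$ the norm for which the standard basis is orthogonal and $\|e_i\|=2^i$. Every upper unitriangular integer matrix with $|x_{ij}|\le 2^{(j-i)/2}$ has operator norm less than $4$. There are at least $2^{(n^3-n)/12}$ such matrices.
\end{exam}

Irreducibility of the monodromy only bounds the ratios of consecutive successive minima, and so does not exclude such lattices. We will use the polarization as well. Short periods span isotropic sublattices, and these give rise to superharmonic functions.

\section{Bounding the energy of the slopes}\label{energysection}

\subsection{Period maps}
Write $B=\Gamma\backslash\HH$, where $\HH$ is the upper half plane with its metric of curvature $-1$. Let $a<\infty$ be the area of $B$. Let $L=\ZZ^{2g}$ with a unimodular alternating form $E$.

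A principally polarized abelian scheme over $B$ amounts to a homomorphism $\rho:\Gamma\to\Sp(L)$ and a $\rho$-equivariant holomorphic map from $\HH$ to the Siegel space of $(L_\RR,E)$ \cite[4.4.3]{HodgeII}. Any \emph{real} symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$ of $L_\RR$ turns this map into a holomorphic symmetric matrix $\tau=X+iY$ with $Y>0$. The length of a period at $z\in\HH$ is given by
\begin{equation}\label{norm}
\Big\|\sum_i (m_ie_i+n_if_i)\Big\|_z^2=(m+Xn)^TY^{-1}(m+Xn)+n^TYn.
\end{equation}
These norms satisfy $\|\rho(\gamma)v\|_{\gamma z}=\|v\|_z$. For each of them, $E$ identifies $L$ isometrically with its dual. In particular $\covol L=1$ and $|E(v,w)|\le\|v\|_z\|w\|_z$. The entries of $Y$ are harmonic functions of $z$.

\begin{lem}[Schwarz lemma]\label{schwarz}
For $v\in L_\RR$ we have $\|v\|_{z'}\le e^{d(z,z')/2}\|v\|_z$.
\end{lem}

\begin{proof}
Assume $v\neq0$ and choose the basis so that $e_1=v$. Then
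$$\|v\|^{-2}=1/(Y^{-1})_{11}=\min\{n^TYn: n\in\RR^g,\ n_1=1\}.$$
Each $n^TYn$ is positive and harmonic. By Harnack's inequality it changes by a factor of at most $e^{d(z,z')}$ between $z$ and $z'$.
\end{proof}

\subsection{Slopes}
For a Euclidean lattice $M$, put $\deg M=-2\log\covol M$, with $\deg 0=0$. The \emph{polygon} of $M$ is the upper boundary of the convex hull of the points $(\rk\Lambda,\deg\Lambda)$, where $\Lambda$ runs over the sublattices of $M$. Let $s_1\ge s_2\ge\cdots$ be its slopes over $[0,1],[1,2],\dots$. By definition,
\begin{equation}\label{firstslope}
\|v\|^2\ge e^{-s_1}\quad\text{for all nonzero } v\in M.
\end{equation}

We use two standard facts, due to Stuhler \cite{Stuhler} and Grayson \cite{Grayson}.
\begin{itemize}
\item Each vertex of the polygon comes from a unique sublattice. These sublattices are primitive and form a flag, the \emph{Harder--Narasimhan (HN) flag}.
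\item The HN flag of the dual lattice consists of their annihilators, and its slopes are the $-s_i$.
\end{itemize}

From now on $s_1(z)\ge\dots\ge s_{2g}(z)$ are the slopes of $(L,\|\cdot\|_z)$. They are $\Gamma$-invariant functions. For any flag $\cF=(0=\Lambda_0\subsetneq\dots\subsetneq\Lambda_m=L)$ of primitive sublattices, put
$$r_j=\rk\Lambda_j-\rk\Lambda_{j-1},\qquad \sigma_j=(\deg\Lambda_j-\deg\Lambda_{j-1})/r_j.$$
The $\sigma_j$ are smooth functions on $\HH$. Lemma \ref{schwarz} passes to the induced norms on $\Lambda_j/\Lambda_{j-1}$, so
\begin{equation}\label{gradient}
|\nabla\sigma_j|\le1.
\end{equation}

Suppose that $\cF$ is the HN flag at $z$. Self-duality gives $\Lambda_j^\perp=\Lambda_{m-j}$ and $\sigma_{m+1-j}(z)=-\sigma_j(z)$, where $\perp$ refers to $E$. Hence at most $g$ of the $s_i(z)$ are positive, and
\begin{equation}\label{isotropic}
\sigma_j(z)>0\ \Longrightarrow\ \Lambda_j\text{ is isotropic}.
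\end{equation}

\subsection{Isotropic sublattices}
Laplacians of Hodge volumes of isotropic subspaces have been studied in Teichm\"uller dynamics \cite{Forni,FMZ}. We need an inequality of this kind for subquotients.

\begin{lem}\label{superharmonic}
Let $\Lambda'\subset\Lambda$ be primitive isotropic sublattices of $L$ of ranks $k'<k$, and let $\sigma=(\deg\Lambda-\deg\Lambda')/(k-k')$. Then $e^\sigma$ is superharmonic. Equivalently, $\Delta\sigma\le-|\nabla\sigma|^2$.
\end{lem}

\begin{proof}
Choose the symplectic basis so that $e_1,\dots,e_{k'}$ is a basis of $\Lambda'$ and $e_1,\dots,e_k$ is a basis of $\Lambda$. Write $Y_{>k}$ for the principal submatrix of $Y$ with indices greater than $k$. By \eqref{norm}, the Gram matrix of $\Lambda$ is the upper left $k\times k$ block of $Y^{-1}$. Jacobi's identity gives $e^{\deg\Lambda}=\det Y/\det Y_{>k}$, and likewise for $\Lambda'$. Therefore
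$$e^{\sigma}=(\det P)^{1/(k-k')},$$
where $P$ is the Schur complement of $Y_{>k}$ in $Y_{>k'}$.

For each vector $n$, the number $n^TPn$ is the minimum of the quadratic form $Y_{>k'}$ over the vectors extending $n$. It is thus a concave function of $Y$. The function $\det^{1/(k-k')}$ is concave and increasing on positive definite matrices of size $k-k'$. So $e^\sigma$ is a smooth concave function of the harmonic matrix $Y$.
\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{energy}
The functions $s_i$ are $1$-Lipschitz, and for every $t>0$,
$$\int_B\ \sum_{i:\,s_i>t}|\nabla s_i|^2\ \le\ g\,a\,e^{-t}.$$
\end{prop}

\begin{proof}
Define a Lipschitz function $\varphi\geq0$ by
$$\varphi(s)=\begin{cases}0& s\le0,\\ e^s-1&0\le s\le t,\\ e^t-1& s\ge t.\end{cases}$$
To each flag $\cF$ attach the locally Lipschitz vector field
$$\xi_\cF=\sum_j r_j\,\varphi(\sigma_j)\nabla\sigma_j.$$
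Put $\xi(z)=\xi_{\cF(z)}(z)$, where $\cF(z)$ is the HN flag at $z$. This field is $\Gamma$-invariant, and $|\xi|\le ge^t$ by \eqref{gradient}.

\emph{Regularity.} Work on a closed disc in $\HH$. A sublattice whose point lies on the polygon has covolume at most $1$, because the polygon is concave and both of its endpoints have height $0$. By Lemma \ref{schwarz}, only finitely many sublattices have covolume at most $1$ somewhere on the disc. So the polygon varies continuously, and only finitely many HN flags occur.

Let $Z_\cF$ be the closure of the set where $\cF(z)=\cF$, and let $z\in Z_\cF$. By continuity, the broken line through the points $(\rk\Lambda_j,\deg\Lambda_j)$ of $\cF$ is the polygon at $z$. Hence
$$s_i(z)=\sigma_j(z)\quad\text{for }\rk\Lambda_{j-1}<i\le\rk\Lambda_j.$$
By uniqueness at the vertices, $\cF(z)$ is a subflag of $\cF$. Along one edge of the polygon the numbers $\varphi(\sigma_j(z))$ are equal and the sum $\sum r_j\nabla\sigma_j$ telescopes. It follows that $\xi(z)=\xi_\cF(z)$.

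Thus the disc is covered by finitely many closed sets, on each of which $\xi$ agrees with a Lipschitz field. This makes $\xi$ Lipschitz on the disc: along a segment, move to the last point of a closed set containing the starting point, and repeat. The same argument shows that $s_i$ is $1$-Lipschitz.

\emph{The divergence.} Lipschitz maps which agree on a set have the same derivative almost everywhere on it. So, almost everywhere on the set where $\cF(z)=\cF$, we have $\nabla s_i=\nabla\sigma_j$ and
$$\dv\xi=\sum_jr_j\left(\varphi'(\sigma_j)|\nabla\sigma_j|^2+\varphi(\sigma_j)\Delta\sigma_j\right).$$
The corners of $\varphi$ do not matter, since $\nabla\sigma_j$ vanishes almost everywhere on each level set of $\sigma_j$. If $\varphi(\sigma_j(z))\ne0$, then $\Lambda_j$ is isotropic by \eqref{isotropic}, and Lemma \ref{superharmonic} applies. Therefore, almost everywhere,
\begin{align*}
\dv\xi&\le\sum_i\big(\varphi'(s_i)-\varphi(s_i)\big)|\nabla s_i|^2\\
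&=\sum_{0<s_i<t}|\nabla s_i|^2-(e^t-1)\sum_{s_i>t}|\nabla s_i|^2\\
&\le g-e^t\sum_{s_i>t}|\nabla s_i|^2.
\end{align*}

\emph{Integration.} Cut off the cusps of $B$, if any, along horocycles of total length $\epsilon$. On the remaining compact surface $B_\epsilon$, the divergence theorem gives $\int_{B_\epsilon}\dv\xi\ge-ge^t\epsilon$. Hence
$$e^t\int_{B_\epsilon}\sum_{s_i>t}|\nabla s_i|^2\le ga+ge^t\epsilon.$$
Let $\epsilon\to0$.
\end{proof}

\section{Bounding the shortest period}

Fix a point $z_0\in\HH$ above $b$ and generators $\gamma_1,\dots,\gamma_r$ of $\Gamma$.

\subsection{A short period gives an invariant sublattice}
The next proof is an instance of the classical length--area method.

\begin{prop}\label{gap}
There is a constant $c=c(B,b)>0$ with the following property. Suppose that $\|v\|_{z_0}<c/g$ for some nonzero $v\in L$. Then $L$ has a nonzero $\Gamma$-invariant primitive isotropic sublattice $\Lambda$, all of whose slopes exceed $1$ at some point of $\HH$.
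\end{prop}

\begin{proof}
Let $D$ be the disc of radius $1$ about $z_0$. Choose smooth paths $p_j:[0,1]\to\mathrm{PSL}_2(\RR)$ from $1$ to $\gamma_j$. For $z\in D$, the path $\beta_{j,z}(x)=p_j(x)z$ joins $z$ to $\gamma_jz$. These paths have bounded speed and stay in a fixed compact set, and each $p_j(x)$ preserves area. So there is a constant $K=K(B,b)$ such that
\begin{equation}\label{average}
\frac1{\mathrm{area}(D)}\int_D\Big(\sum_{j=1}^r\int_{\beta_{j,z}}f\,d\ell\Big)dz\le K\int_Bf
\end{equation}
for every nonnegative $\Gamma$-invariant Borel function $f$. We may assume $Ka\ge1$. Put
$$t=2\log(2Kga)>1,\qquad c=(2eKa)^{-1}.$$

Let $\tilde s_i=\max(s_i,t)$ and $f=\sum_i|\nabla\tilde s_i|$. Only the indices $i\le g$ contribute. By Cauchy--Schwarz and Proposition \ref{energy},
$$\int_Bf\le(ga)^{1/2}(gae^{-t})^{1/2}=\frac1{2K}.$$
By Fubini, for almost every $z\in D$ the functions $\tilde s_i$ are differentiable at $\beta_{j,z}(x)$ for almost every $x$. So \eqref{average} provides a point $z\in D$ for which the total variations of all the $\tilde s_i$, along all the paths $\beta_{j,z}$, add up to at most $1/2$. In particular, some $u\in(t,t+1)$ is not a value of any $s_i$ on these paths.

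At a point $w$ of one of the paths, let $\Lambda(w)$ be the member of the HN flag whose slopes are the $s_i(w)$ exceeding $u$. Its rank is constant along the paths. It is the unique sublattice of that rank with maximal degree, and only finitely many sublattices compete, so $\Lambda(w)$ is itself constant along the paths. Call it $\Lambda$. By equivariance,
$$\rho(\gamma_j)\Lambda=\rho(\gamma_j)\Lambda(z)=\Lambda(\gamma_jz)=\Lambda.$$
It is isotropic by \eqref{isotropic}, and its slopes at $z$ exceed $u>1$.

Finally, \eqref{firstslope} and the hypothesis give $s_1(z_0)>2\log(g/c)=t+2$. Hence $s_1(z)>t+1>u$, and $\Lambda\ne0$.
\end{proof}

\subsection{Deforming away from the cusp}
Let $\Lambda\subset L$ be a $\Gamma$-invariant primitive isotropic sublattice of rank $k\geq1$. Choose the symplectic basis so that $e_1,\dots,e_k$ is a basis of $\Lambda$. Let $P$ be the Schur complement of $Y_{>k}$ in $Y$, so that $P^{-1}$ is the Gram matrix of $\Lambda$. The following fact is well known; we include its short proof.

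\begin{lem}\label{constant}
The norm $\|\cdot\|_z$ on $\Lambda$ does not depend on $z$. In particular it is $\Gamma$-invariant, and $\Gamma$ acts on $\Lambda$ through a finite group.
\end{lem}

\begin{proof}
The function $(\det P)^{1/k}=e^{\deg\Lambda/k}$ is positive and $\Gamma$-invariant. It is superharmonic by Lemma \ref{superharmonic}. On a compact Riemann surface minus finitely many points, such a function is constant. In a local conformal coordinate $x_1+ix_2$ we get
$$0=\Delta\log\det P=\tr(P^{-1}\Delta P)-\sum_{\alpha=1}^2\tr\big((P^{-1/2}\,\partial_\alpha P\,P^{-1/2})^2\big).$$
Each $n^TPn$ is concave in $Y$, so $\Delta P$ is negative semidefinite. Thus both terms vanish, and $dP=0$.
\end{proof}

For a Euclidean lattice $M$, let $\deg^+M\ge0$ be the largest degree of a sublattice. It is the sum of the positive slopes of $M$. For a primitive sublattice $M'\subset M$ we have
\begin{equation}\label{subadditive}
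\deg^+M\le\deg^+M'+\deg^+(M/M').
\end{equation}
Indeed, the degree of a sublattice of $M$ is at most the degree of its intersection with $M'$ plus the degree of its image in $M/M'$.

\begin{prop}\label{deform}
Suppose that all slopes of $\Lambda$ exceed $1$. Then there is a $\rho$-equivariant holomorphic period map $\tau'$ for which $\deg^+L$, computed at $z_0$, is smaller by $k$ than it is for $\tau$.
\end{prop}

\begin{proof}
By Lemma \ref{constant}, the tensor $\sum_{i,j\le k} P_{ij}\,e_i\otimes e_j$ is constant and $\Gamma$-invariant. So for each $\zeta\in\CC$, the element
$$v\mapsto v+\zeta\sum_{i,j\le k}P_{ij}E(e_i,v)e_j$$
of $\Sp(L_\CC)$ commutes with $\rho(\Gamma)$. On the Lagrangian Grassmannian, which contains Siegel space, these elements act by translating $\tau$ by the complex multiples of $\diag(P,0)$. Hence
$$\tau'=\tau-i(1-e^{-1})\diag(P,0)$$
is holomorphic and $\rho$-equivariant. Its imaginary part has lower right block $Y_{>k}$, with Schur complement $P/e$. So $\tau'$ takes values in Siegel space.

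Passing from $\tau$ to $\tau'$ multiplies the Gram matrix of $\Lambda$ by $e$. All slopes of $\Lambda$ drop by $1$ and remain positive. The norm on $\Lambda^\perp/\Lambda$ is unchanged, because by \eqref{norm} it depends only on the block $\tau_{>k}$.

It now suffices to prove that, for both period maps,
$$\deg^+L=\deg\Lambda+\deg^+(\Lambda^\perp/\Lambda).$$
Taking preimages of sublattices of $\Lambda^\perp/\Lambda$ gives the inequality $\ge$. Since the slopes of $\Lambda$ are positive, $\deg^+\Lambda=\deg\Lambda$. Since $L/\Lambda^\perp$ is isometric to the dual of $\Lambda$, we also have $\deg^+(L/\Lambda^\perp)=0$. So \eqref{subadditive} gives the inequality $\le$.
\end{proof}

\subsection{Proof of Theorem \ref{periods}}
As long as there is a nonzero period of length less than $c/g$ at $z_0$, Proposition \ref{gap} supplies an invariant sublattice $\Lambda$. Its slopes exceed $1$ everywhere, by Lemma \ref{constant}. Proposition \ref{deform} then lowers $\deg^+L$ at $z_0$ by at least $1$, without changing $\rho$. As $\deg^+L\ge0$, this process stops. The last period map defines $A'$.

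If even one step is needed, then $\Gamma$ acts on some $\Lambda\neq0$ through a finite group. By the theorem of the fixed part \cite[4.1.2]{HodgeII}, the pullback of $A$ to a finite \'etale Galois cover has a nonzero maximal constant abelian subscheme. This descends to a nonzero isotrivial abelian subscheme of $A$. \qed

\section{Bounding the number of monodromy representations}

By the Lefschetz theorem for quasi-projective varieties \cite[II.5.1]{GM}, a positive-dimensional $S$ contains a smooth connected curve $B$ such that $\pi_1(B)\to\pi_1(S)$ is onto. After deleting points we may assume that $B$ is hyperbolic. Then $N(S,g)\le N(B,g)$ and $U(S,g)\le U(B,g)$, so it is enough to treat $B$. Implied constants in this section may depend on $B$.

By Lemma \ref{schwarz}, each $\rho(\gamma_j)$ has operator norm at most
$$\kappa=\max_je^{d(z_0,\gamma_jz_0)/2}$$
for $\|\cdot\|_{z_0}$. This constant does not depend on $g$ or on the family.

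\subsection{Principal polarizations}
Given the monodromy $\rho$, equip $L$ with the norm at $z_0$ of the family $A'$ from Theorem \ref{periods}. Write $\lambda_i$ for successive minima. Banaszczyk's transference theorem \cite{Banaszczyk} states that $\lambda_1(M^*)\lambda_n(M)\le n$ for a lattice $M$ of rank $n$. Since $L$ is self-dual,
\begin{equation}\label{minima}
\lambda_1(L)\ge c/g,\qquad\lambda_{2g}(L)\le2g^2/c.
\end{equation}
A Korkine--Zolotarev basis $v_1,\dots,v_{2g}$ of $L$ satisfies $\|v_i\|^2\le\frac{i+3}4\lambda_i^2$ \cite[Theorem 2.1]{LLS}. Hence $\|v_i\|^2\le8g^5/c^2$.

The integers
$$E(v_i,v_{i'})\quad(i<i'),\qquad E(\rho(\gamma_j)v_i,v_{i'})\quad(\text{all }i,i',j)$$
determine the triple $(L,E,\rho)$ up to isomorphism. There are at most $(4r+2)g^2$ of them, and each has absolute value at most $8\kappa g^5/c^2$. Therefore
$$N(B,g)\le\left(1+16\kappa g^5/c^2\right)^{(4r+2)g^2}.$$
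This proves the upper bounds in Theorem \ref{main}.

\subsection{Counting direct summands}
Zarhin's trick will reduce Theorem \ref{unpolarized} to counting direct summands. Let $H$ be a free abelian group of rank $n$. For an order $R$ in a semisimple unital subalgebra of $\End(H_\QQ)$, with $\ZZ$-basis $(x_i)$, put
$$\delta(R)=|\det(\tr_{H}(x_ix_j))|.$$
This is a positive integer. We bound the global count by a local index times class numbers, as in \cite[\S3.2]{LT}.

\begin{lem}\label{idempotents}
There is an absolute constant $C$ such that the idempotents of $R$ fall into at most $\delta(R)^2\,\big(C(1+\log\delta(R))\big)^n$ conjugacy classes under $R^\times$.
\end{lem}

\begin{proof}
Let $O\supset R$ be a maximal order and $m=[O:R]$, so that $\delta(R)=m^2\delta(O)$. Each $O^\times$-class of idempotents breaks into at most $[O^\times:R^\times]$ classes under $R^\times$.

\emph{The index.} We have $[O^\times:R^\times]\le\prod_{p\mid m}[O_p^\times:R_p^\times]$. Write
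$$R_p/\mathrm{rad}(R_p)=\prod_i M_{k_i}(\mathbb F_{q_i}).$$
Orthogonal idempotents lift to $R_p$, which acts faithfully on $H\otimes\QQ_p$, so $\sum k_i\le n$. The units therefore make up a proportion at least $(1-1/p)^n$ of $R_p$. Additive Haar measure is invariant under multiplication by $O_p^\times$, and so
$$[O^\times:R^\times]\le m\prod_{p\mid m}(1-1/p)^{-n}\le m(1+\log_2m)^n.$$

\emph{The maximal order.} The $O^\times$-class of an idempotent $\varepsilon$ is determined by the isomorphism classes of the modules $O\varepsilon$ and $O(1-\varepsilon)$. There are at most $2^n$ possibilities for their rational types.

Let $O'$ be a simple factor of $O$. Let $F$ be the centre of $O'_\QQ$, with degree $f$, absolute discriminant $d_F$ and class number $h_F$. We claim that there are at most $C_1^f\delta(O')$ isomorphism classes of $O'$-lattices of a given rational type, with $C_1$ absolute.

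On $O'$, the form $\tr_H$ is a positive integer multiple of the reduced trace to $\QQ$, so $\delta(O')\ge d_F$. Every ideal class of $F$ contains an ideal of norm at most $d_F^{1/2}$, so
$$h_F\le d_F\zeta_F(2)\le d_F\zeta(2)^f.$$
The lattices of a given nonzero rational type form one genus. Their classes correspond to the ideal classes of a maximal order in their endomorphism algebra $Q$. By Eichler's theorem \cite[\S\S34--35]{Reiner}, there are at most $2^fh_F$ of these, unless $Q$ is a totally definite quaternion algebra.

In that case let $\mathfrak d$ be the discriminant of $Q$. Then $\delta(O')\ge d_F^4(N\mathfrak d)^2$. Eichler's mass formula \cite[Chapter 26]{Voight} reads
$$\sum_{[I]}\frac1{w_I}=2^{1-f}|\zeta_F(-1)|\,h_F\prod_{\mathfrak p\mid\mathfrak d}(N\mathfrak p-1),$$
and $|\zeta_F(-1)|\le d_F^{3/2}$ by the functional equation. Each $w_I$ is the order of a finite subgroup of $Q^\times/F^\times\subset SO(3)$. An element of order $l$ in such a group forces $\cos(2\pi/l)\in F$, so $w_I=O(f^2)$. The claim follows in this case too.

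The degrees $f$ of the simple factors add up to at most $n$. So $O$ has at most $2^nC_1^{2n}\delta(O)^2$ classes of idempotents. Multiplying by the bound for the index proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{unpolarized}}
Let $A/B$ be any abelian scheme of relative dimension $g$. By Zarhin's trick \cite{Zarhin}, the generic fibre of $(A\times A^\vee)^4$ has a principal polarization, and this extends over $B$. Its monodromy lattice $H$ has rank $n=16g$ and contains $H_1(A_b,\ZZ)$ as a $\Gamma$-equivariant direct summand. There are at most $N(B,8g)$ possibilities for $H$.

Fix $H$, and let $R=\End_\Gamma(H)$. The algebra $R_\QQ$ is semisimple \cite[4.2.6]{HodgeII}. Conjugate idempotents of $R$ have isomorphic images. By Lemma \ref{idempotents} and Theorem \ref{main}, it remains to prove that $\log\delta(R)\ll g^2\log g$.

Give $H$ the norm supplied by Theorem \ref{periods}. Give $\End(H)=H\otimes H^*$ the Hilbert--Schmidt norm, for which it has covolume $1$. A nonzero endomorphism is nonzero on some lattice vector of length at most $\lambda_n(H)$. By \eqref{minima}, its norm is at least $\lambda_1(H)/\lambda_n(H)\gg g^{-3}$.

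The ring $R$ is the kernel of
$$T:\End(H)\to\End(H)^r,\qquad x\mapsto\big(x\rho(\gamma_j)-\rho(\gamma_j)x\big)_j,$$
and $T$ has operator norm at most $2\kappa\sqrt r$. So every nonzero vector of the quotient lattice $\End(H)/R$ has length $\gg g^{-3}$. By Minkowski's theorem, a lattice of rank $d$ with first minimum $\mu$ has covolume at least $(\mu/\sqrt d)^d$. Here $d\le n^2$, and hence
$$\log\covol R=-\log\covol(\End(H)/R)\le O(g^2\log g).$$
Finally $|\tr(xy)|\le\|x\|\|y\|$, so $\delta(R)\le(\covol R)^2$. \qed

\section{Lower bounds}

\subsection{Polarizations on a power of an elliptic curve}
The count of principal polarizations by hermitian lattices and the mass formula follows \cite[\S\S4--5]{LT}. We add a twist, so that the monodromy remembers the polarization.

Let $\omega=e^{2\pi i/3}$, and let $(M,h)$ be a positive definite unimodular hermitian $\ZZ[\omega]$-lattice of rank $g$. The alternating form $E=\frac2{\sqrt3}\,\mathrm{Im}\,h$ is integral and unimodular on $M$. It defines a principal polarization on $M_\RR/M$ which is invariant under $\omega$.

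As $B$ is hyperbolic, $H_1(B,\ZZ)$ has positive rank. Fix a surjection $\chi:\Gamma\to\langle\omega\rangle$. Twisting the constant family by $\chi$ gives a principally polarized abelian scheme over $B$ with monodromy $\gamma\mapsto\chi(\gamma)\in\Sp(M,E)$. If two lattices give conjugate monodromy, the conjugating map is $\ZZ[\omega]$-linear and preserves $E$. It therefore preserves $h$.

So $N(B,g)$ is at least the number of classes in the genus of the standard lattice $\ZZ[\omega]^g$, which is at least the mass of that genus. By the mass formula \cite[Theorem 10.20]{GY}, the mass is
$$3^{g(g+1)/4}\prod_{d=1}^g\frac{(d-1)!}{(2\pi)^d}$$
times an Euler product of size $e^{O(g)}$. By Stirling's formula, its logarithm is $\frac12g^2\log g+O(g^2)$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Two examples without isotrivial factors}

\begin{exam}
Suppose that $B$ carries a non-isotrivial elliptic curve $\mathcal E$, with monodromy lattice $V$. For every positive definite unimodular $\ZZ$-lattice $M$ of rank $g$, the abelian scheme $\mathcal E\otimes M$ is principally polarized. Since $\End_\Gamma(V)=\ZZ$, every equivariant symplectic isomorphism $V\otimes M\to V\otimes M'$ comes from an isometry $M\to M'$. By the Siegel mass formula \cite[Chapter II]{MH}, there are at least $\exp(\frac14g^2\log g-O(g^2))$ classes of such lattices. On such a curve, the order of growth in Theorem \ref{main} is thus attained by families with no isotrivial factor.
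\end{exam}

\begin{exam}\label{hecke}
Keep $\mathcal E$, and write $\mathcal E_b=\CC/(\ZZ+\ZZ\tau)$. For a prime $\ell$, let $B_\ell\to B$ be the \'etale cover of degree $\ell+1$ parametrizing subgroups $G\subset\mathcal E$ of order $\ell$. The Weil restriction of $\mathcal E/G$ to $B$ is principally polarized, has dimension $g=\ell+1$, and has no isotrivial factor. Its fibre at $b$ has the polarized factor $\CC/(\ZZ+\ZZ\ell\tau)$, and hence a period of length $(\ell\,\mathrm{Im}\,\tau)^{-1/2}\asymp g^{-1/2}$.
\end{exam}

\section{Speculation}

Theorem \ref{main} gives the order of magnitude of $\log N(B,g)$, but not its leading constant. The best exponent of $g$ in Theorem \ref{periods} lies between $1/2$ and $1$, and we have not determined it either.

\begin{ques}
Is $\log N(B,g)\sim\frac12g^2\log g$ for every hyperbolic curve $B$? Is $\log U(B,g)\ll_B g^2$?
\end{ques}

The factor $\log g$ in our lower bounds comes entirely from the choice of polarization, which is the reason for the second question.

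Lemma \ref{superharmonic} uses the harmonicity of $\mathrm{Im}\,\tau$, and we do not know a substitute for it in higher weight.

\begin{ques}
Fix $S$ and a weight $w$. Is the number of rank $n$ integral local systems on $S$ underlying an effective polarizable variation of Hodge structure of weight $w$ at most $\exp(O(n^2\log n))$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Arakelov}
Arakelov. \emph{Families of algebraic curves with fixed degeneracies}. Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

\bibitem{Autissier}
Autissier. \emph{Un lemme matriciel effectif}. arXiv:1104.5644.

\bibitem{Banaszczyk}
Banaszczyk. \emph{New bounds in some transference theorems in the geometry of numbers}. Math. Ann. 296 (1993), 625--635.

\bibitem{Caporaso}
Caporaso. \emph{On certain uniformity properties of curves over function fields}. Compositio Math. 130 (2002), 1--19.

\bibitem{HodgeII}
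Deligne. \emph{Th\'eorie de Hodge II}. Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{Deligne}
Deligne. \emph{Un th\'eor\`eme de finitude pour la monodromie}. Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{ET}
Engel, Tayou. \emph{On the non-abelian Hodge locus I}. arXiv:2305.00943.

\bibitem{Faltings}
Faltings. \emph{Arakelov's theorem for abelian varieties}. Invent. Math. 73 (1983), 337--347.

\bibitem{Forni}
Forni. \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}. Ann. of Math. 155 (2002), 1--103.

\bibitem{FMZ}
Forni, Matheus, Zorich. \emph{Lyapunov spectrum of invariant subbundles of the Hodge bundle}. Ergodic Theory Dynam. Systems 34 (2014), 353--408.

\bibitem{GY}
Gan, Yu. \emph{Group schemes and local densities}. Duke Math. J. 105 (2000), 497--524.

\bibitem{GM}
Goresky, MacPherson. \emph{Stratified Morse theory}. Springer, 1988.

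\bibitem{Grayson}
Grayson. \emph{Reduction theory using semistability}. Comment. Math. Helv. 59 (1984), 600--634.

\bibitem{Heier}
Heier. \emph{Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus}. J. Math. Pures Appl. 83 (2004), 845--867.

\bibitem{HT}
Heier, Takayama. \emph{On uniformly effective birationality and the Shafarevich conjecture over curves}. arXiv:1105.3439.

\bibitem{LLS}
Lagarias, Lenstra, Schnorr. \emph{Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice}. Combinatorica 10 (1990), 333--348.

\bibitem{LT}
Lipnowski, Tsimerman. \emph{How large is $A_g(\mathbb F_q)$?} Duke Math. J. 167 (2018), 3403--3453. Section numbers refer to the arXiv version of November 2015.

\bibitem{Masser}
Masser. \emph{Small values of heights on families of abelian varieties}. Lecture Notes in Math. 1290, Springer, 1987, 109--148.

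\bibitem{MH}
Milnor, Husemoller. \emph{Symmetric bilinear forms}. Springer, 1973.

\bibitem{Parshin}
Parshin. \emph{Algebraic curves over function fields I}. Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968), 1191--1219.

\bibitem{Reiner}
Reiner. \emph{Maximal orders}. Academic Press, 1975.

\bibitem{Stuhler}
Stuhler. \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}. Arch. Math. 27 (1976), 604--610.

\bibitem{Voight}
Voight. \emph{Quaternion algebras}. Graduate Texts in Mathematics 288, Springer, 2021.

\bibitem{Zarhin}
Zarhin. \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}. Invent. Math. 79 (1985), 309--321.

\end{thebibliography}
\end{document}
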